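\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\les}{\lesssim}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\sa}{\mathsf a}
\newcommand{\sB}{\mathsf b}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Radiation Damping and Long Range Scattering for the\\
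cubic Klein-Gordon equation with an internal mode}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
We study small solutions of the one dimensional equation
\begin{equation}\label{eq:model}
\square u+u+V(x)u=\alpha(x)u^2-\beta u^3,\qquad \beta>0,
\end{equation}
where $V$ and $\alpha$ are localized and $L=-\pa_x^2+1+V$ has an \emph{internal mode}, that is, an eigenvalue $\Omega^2\in(0,1)$. When $V=\alpha=0$, Delort \cite{D1} showed that small solutions behave like
\begin{equation}\label{eq:asym}
\rho^{-1/2}a(y)\cos\big(\rho+\tfrac38\beta a(y)^2\ln\rho+b(y)\big),\qquad t=\rho\cosh y,\quad x=\rho\sinh y .
\end{equation}
Lindblad and Soffer \cite{LS1} constructed solutions with prescribed smooth asymptotic data $(a,b)$ of any size, and in \cite{LS2} they gave a short proof of completeness for small data. The main reason for adding $V$ and $\alpha$ is that perturbations of kinks satisfy equations of this type, often with an internal mode.

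An internal mode loses its energy to radiation through a nonlinear resonance, as was shown in three dimensions by Sigal \cite{S} and Soffer and Weinstein \cite{SW}. In \eqref{eq:model} its amplitude should decay like $t^{-1/2}$, with a constant that does not depend on the size of the data. It then drives the radiation by a resonant source of size $1/t$. As a result the profile $a$ is neither small nor regular, and the long range term $u^3$ cannot be treated as a perturbation.

The known global decay results with an internal mode exclude this term. Kopylova and Komech \cite{KK2} assume that the nonlinearity vanishes to high order at spatial infinity. Chen, Diebou, Kairzhan and Pusateri \cite{CDKP} recently reached the power $u^4$, with decay $t^{-1/2}\ln t$, and left the cubic problem open. With cubic terms present there are local results without a rate \cite{KMM,CLY}, and decay estimates up to time $\ep^{-4+}$ for the $\phi^4$ kink \cite{DM}. Related resonant sources were studied in \cite{GP,LLSS,LuS}.

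Here we solve the defocusing cubic problem for all time, under an explicit inequality on the coefficients. We allow the more general equation
\begin{equation}\label{eq:nlkg}
(\pa_t^2+L)u=\cN=\alpha_2(x)u^2+\alpha_3(x)u^3+\alpha_4(x)u^4-\beta u^3+\alpha_5(x,u)u^5,\qquad\beta>0 .
\end{equation}
The functions $V,\alpha_2,\alpha_3,\alpha_4$ are real and Schwartz, and $\alpha_5$ is real with all derivatives bounded for $|u|\le1$. We work either with all real functions or, if the equation preserves oddness, with odd functions only. In the chosen class we assume that
\begin{equation}\label{eq:H}
\text{$L$ has exactly one eigenvalue $\Omega^2$,\quad $\tfrac12<\Omega<1$,\quad and $Lf=f$ has no bounded solution $f\ne0$.}
\end{equation}
Let $Y$ be the normalized eigenfunction, $P_c=1-\jp{\cdot,Y}Y$ and $k=\sqrt{4\Omega^2-1}$. Put
\[
G_0=2L^{-1}(\alpha_2Y^2),\qquad G_2=(L-4\Omega^2+i0)^{-1}(\alpha_2Y^2),\qquad
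\gamma_\pm=\lim_{x\to\pm\infty}e^{ik|x|}G_2(x).
\]
The Fermi golden rule constant and the nonlinear frequency shift are
\begin{equation}\label{eq:constants}
\Gamma=\frac{2k}{\Omega}\big(|\gamma_+|^2+|\gamma_-|^2\big),\qquad
\Lambda=\frac1{2\Omega}\int\Big(3(\beta-\alpha_3)Y^4-2\alpha_2Y^2(G_0+\Re G_2)\Big)dx .
\end{equation}
We write $u=AY+v$ with $v=P_cu$, and $z=\frac12(A-i\dot A/\Omega)$. Data are given at $t=1$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:H} and
\begin{equation}\label{eq:cond}
\Gamma>0,\qquad \Lambda^2>\tfrac32\beta k^2\max\big(|\gamma_+|^2,|\gamma_-|^2\big).
\end{equation}
There are positive constants $N,\ep_0,\delta,C$ such that if $\ep=\|\jp x^N(u,u_t)(1)\|_{H^N\times H^{N-1}}\le\ep_0$, then the solution of \eqref{eq:nlkg} has the following properties.

{\rm(i)} $\|u(t)\|_{L^\infty}\le Ct^{-1/2}$ for all $t\ge1$.

{\rm(ii)} There is a bounded continuous function $ae^{ib}$ on $\{y:|\sinh y|\ne k\}$ such that, as $t\to\infty$ and uniformly on compact subsets of this set,
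\[
v(t,x)=\rho^{-1/2}a(y)\cos\big(\rho+\tfrac38\beta a(y)^2\ln\rho+b(y)\big)+o(t^{-1/2}).
\]

{\rm(iii)} Either $z=O(1/t)$, or for some real constant $\vartheta$
\[
z(t)=(\Gamma t)^{-1/2}e^{i(\Omega t+(\Lambda/\Gamma)\ln t+\vartheta)}\big(1+O(t^{-\delta/2})\big).
\]
If $|z(1)|\ge\ep^{1+\delta/4}$, the second case occurs and $\frac12\le|z(t)|^2(|z(1)|^{-2}+\Gamma t)\le2$ for all $t\ge 1$.

{\rm(iv)} The remainder $R=v-2\Re(z^2P_cG_2)-|z|^2P_cG_0$ satisfies $\int_1^\infty\!\int_{|x|\le X}t^{1+\delta}R^2\,dxdt<\infty$ for every $X$.
\end{theorem}

\begin{cor}\label{cor:kink}
Let $U$ be smooth, even and positive on $(-\psi_0,\psi_0)$. Suppose that at $\psi_0$ we have $U=U'=U'''=U^{(5)}=0$, $U''=1$ and $U^{(4)}=6\beta>0$. Let $K$ be the odd kink of $\square\psi+U'(\psi)=0$. If $u=\psi-K$ is odd, and its equation satisfies \eqref{eq:H} and \eqref{eq:cond} on odd functions, then the conclusions of Theorem \ref{thm:main} hold for small data.
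\end{cor}
This follows from Taylor's formula, which puts the equation for $u$ in the form \eqref{eq:nlkg}.

\begin{remark}
The coefficients are not assumed to be small. By (iii) the rate in (i) is sharp, and $C$ does not tend to zero with $\ep$.
\end{remark}
\begin{remark}
The constants $\gamma_\pm$ do not depend on $\beta$, while $\Lambda$ is affine in $\beta$ with positive slope. So for given $V$ and $\alpha$ with $\Gamma>0$, the theorem applies to \eqref{eq:model} for all $\beta>0$ outside a bounded interval, which may be empty. We prove nothing for $\beta$ in that interval or for $\beta\le0$. The $\phi^4$ kink itself is not covered.
\end{remark}

The proof uses that, away from the origin, $\theta=\sqrt{6\beta}\,v$ solves the integrable equation $\square\theta+\sinh\theta=0$ up to quintic terms. We therefore follow the scattering data of $\theta$, which take the cubic term into account exactly. At the frequency $\pm k$ emitted by the internal mode, their evolution reduces to the ODE
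\begin{equation}\label{eq:ODE}
\frac{d\Phi}{d\tau}=\begin{pmatrix}-i\Lambda&c\\ \bar c&i\Lambda\end{pmatrix}\Phi,\qquad d\tau=|z|^2dt,\qquad |c|^2=\tfrac32\beta k^2|\gamma_\pm|^2 .
\end{equation}
The second inequality in \eqref{eq:cond} says that its solutions are bounded. In Section 3 we show that bounded scattering data with slightly more than half a derivative force the decay $t^{-1/2}$. In Sections 4 and 5 we show that very little radiation returns to the origin, and this gives the law of the internal mode. In Section 6 we solve the perturbed ODE and close the estimates, and in Section 7 we derive the asymptotics.

The use of inverse scattering for a perturbed integrable equation follows Deift and Zhou \cite{DZ1}. The Riemann--Hilbert formalism is from \cite{BC,DZ2}, and the argument in Section 5 is a perturbative form of the global relation of Fokas \cite{F}. That a logarithmic phase can detune the resonance was observed formally by Bizo\'n and Roma\'nczukiewicz \cite{BR}.

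\section{The scattering data and the bootstrap assumptions}
Since $L\ge\Omega^2$, conservation of energy gives a global solution with $\|(u,u_t)\|_{H^1\times L^2}\les\ep$. It satisfies
\begin{equation}\label{eq:system}
\dot z=i\Omega z-\frac{i}{2\Omega}\jp{\cN,Y},\qquad(\pa_t^2+L)v=P_c\cN .
\end{equation}
Under \eqref{eq:H} we have the local decay estimate
\begin{equation}\label{eq:local}
\|\jp x^{-5}e^{it\sqrt L}P_cf\|_{L^2}\les\jp t^{-3/2}\|\jp x^5f\|_{L^2}.
\end{equation}
See \cite{KK1}, and \cite[Corollary 2.17]{LLSS} for odd $f$ when there is an even threshold resonance.

Let $\chi$ be an even cutoff, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$, and set
\[
\theta=\sqrt{6\beta}\,\chi(x/t)v,\qquad\theta_-=\theta_t-\theta_x,\qquad\cF=\square\theta+\sinh\theta .
\]
For $\la\in\mathbb C\setminus0$ let $\om=\frac12(\la+\la^{-1})$, $\xi=\frac12(\la-\la^{-1})$ and $\phi=\om t-\xi x$. We use the Pauli matrices $\sigma_1,\sigma_3$, and write $\sigma_1=\sigma_++\sigma_-$ with $\sigma_+$ upper and $\sigma_-$ lower triangular. The Lax pair is
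\begin{align*}
4\mathsf X&=i(\la^{-1}\cosh\theta-\la)\sigma_3+\theta_-\sigma_1+i\la^{-1}\sinh\theta\,(\sigma_+-\sigma_-),\\
4\mathsf T&=i(\la^{-1}\cosh\theta+\la)\sigma_3-\theta_-\sigma_1+i\la^{-1}\sinh\theta\,(\sigma_+-\sigma_-).
\end{align*}
A calculation gives $\mathsf X_t-\mathsf T_x+[\mathsf X,\mathsf T]=\frac14\cF\sigma_1$. The Jost solutions $\Psi_\pm$ solve $\pa_x\Psi=\mathsf X\Psi$ and equal $e^{i\phi\sigma_3/2}$ for $\pm x\ge3t$. By variation of constants
\begin{equation}\label{eq:teq}
\pa_t\Psi_\pm=\mathsf T\Psi_\pm+\tfrac14\Psi_\pm\int_{\pm\infty}^x\cF\,\Psi_\pm^{-1}\sigma_1\Psi_\pm\,dx'.
\end{equation}
There are two symmetries. Replacing $\la$ by $-\la$ conjugates $\Psi_\pm$ by $\sigma_1$. Also, $e^{\theta\sigma_1/2}\Psi_\pm$ evaluated at $(t,-x,1/\la)$ are the Jost solutions of $-\theta(t,-x)$. We call this the \emph{reflection}; it reduces estimates for $|\la|\le1$ to the case $|\la|\ge1$.

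For real $\la$ the Jost solutions lie in $SU(1,1)$, and we define
\[
\Psi_+^{-1}\Psi_-=\begin{pmatrix}\sa&\sB\\ \bar\sB&\bar\sa\end{pmatrix},\qquad g=\sB/\bar\sa,\qquad 1-|g|^2=|\sa|^{-2},\qquad g(-\la)=\overline{g(\la)}.
\]
We recall the standard consequences of the Volterra equations for $\mu^\pm=\Psi_\pm e^{-i\phi\sigma_3/2}$, see \cite{FT}. The first column of $\mu^-$, the second column of $\mu^+$ and $\sa$ are bounded and holomorphic in $\Im\la>0$. The other two columns are bounded and holomorphic in $\Im\la<0$. In their closed half planes these columns agree with those of $I+O(1/\la)$ at infinity, and tend to those of $e^{-\theta\sigma_1/2}$ at $0$. Moreover $\sa(0)=\sa(\infty)=1$. On $\R$ we have $|\sa|\ge1$ and $|\mu^-_{11}|\ge1$. Deforming $\theta$ to zero and using the argument principle, we see that $\sa$ and $\mu^-_{11}$ have no zeros in $\Im\la\ge0$. In particular $|\mu^-_{21}/\mu^-_{11}|\le1$ there.

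We say that $f(\la)$ is \emph{of type $t$} if it is holomorphic for $\la\ne0$ and $fe^{-Ct|\Im\xi|}$ is bounded, with $C$ absolute. The entries of $\Psi_\pm(t,x)$, $|x|\le3t$, are of type $t$. Such functions satisfy Bernstein's inequality
\begin{equation}\label{eq:bern}
\|\pa_\xi f\|_{L^r(\R,d\la)}\les t\|f\|_{L^r(\R,d\la)},\qquad r=2,\infty,\qquad \pa_\xi=(\la/\om)\pa_\la .
\end{equation}
Indeed $e^{\pm iCt\xi}f$ lie in the Hardy spaces of the two half planes. One applies Cauchy's estimate on discs of radius $\min(1,\la^2)/2t$ and, for $r=2$, the Carleson embedding theorem.

The constants are chosen in the following order. First comes $K_0$, which depends only on the equation. Let $P_\pm$ be the projections onto the Hardy spaces of $\pm\Im\la>0$. Their $L^q$ norms tend to $1$ as $q\to2$, so we can fix $2<q\le4$ with
\begin{equation}\label{eq:q}
\|P_\pm\|_{L^q\to L^q}(1-K_0^{-4})^{1/2}<1,\qquad\text{and put}\quad
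4\delta=\tfrac12-\tfrac1q,\quad s=\tfrac12+\delta,\quad\tfrac1p=\tfrac12+\tfrac\delta4 .
\end{equation}
Then we choose $K_1$ large, $\kappa>0$ small, an order of differentiation $N_0$ large, $N$ much larger, and finally $\ep$ small. We write $t^{a+}$ for $t^{a+C\kappa}$ with $C$ absolute. Constants in $\les$ may depend on all these parameters except $\ep$.

Let $\Delta_hf=f(\cdot+h)-f$, and for functions of $\la\in\R$ let
\[
\|f\|_{\cB}=\|f\|_{L^\infty}+[f],\qquad[f]=\sup_h|h|^{-1/p}\|\Delta_hf\|_{L^p}.
\]
This is an algebra that contains the functions of bounded variation, and the Hilbert transform $\mathcal H$ is bounded for $[\,\cdot\,]$. Let $m$ be the large even integer from Lemma \ref{lem:osc}, and let
\[
\ell(t)=t^{-1}+\ell_0(t),\qquad \ell_0(t)=\sup_{|x|\le3t^\kappa}|\pa^{\le2}v(t,x)|,\qquad\pa=(\pa_t,\pa_x).
\]
Our bootstrap assumptions are that for $1\le t\le T$
\begin{gather}
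\sup_{\la\in\R}|\Psi_\pm(t,0,\la)|\le K_0,\label{eq:B1}\\
\|\om^mg(t)\|_\cB\le K_1,\qquad|z(t)|\le K_1t^{-1/2},\label{eq:B2}\\
\int_1^Tt^{1-\delta/2}\ell_0^2\,dt\le1 .\label{eq:B3}
\end{gather}
These quantities are continuous in time, and we will improve each bound.

In Sections 3--6, $o(1)$ denotes a quantity that tends to zero with $\ep$, uniformly in $T$. On any fixed interval $[1,t_0]$ we have $u=O(\ep)$ and $e^{-i\om t\sigma_3/2}\Psi_\pm(t,0)=I+O(\ep)$. Hence we may assume that $T$ is large. For the same reason, a time integral that converges uniformly and whose integrand vanishes with $u$ is $o(1)$. We write $I_S=[S,2S]$.

\section{Decay from the scattering data}
In this section $t\le T$ and $|x|\le3t$ are fixed, and $\phi'=\pa_\la\phi$. If $|x|<t$ then $\phi'$ vanishes at $\pm\la_0$, where $\la_0=e^y$. Otherwise it has no zeros.

\begin{lemma}\label{lem:osc}
Let $0\le B\le t^{1/2}$ and $\|G\|_\cB\le1$. Suppose that $G=0$ where $\phi'<0$, and also within distance $Bt^{-1/2}$ of $\pm\la_0$. If $m$ is a large absolute constant, then $f=\om^{1-m}Ge^{i\phi}$ satisfies
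\[
\Big|\int f\,d\la\Big|\les t^{-1/2}\jp B^{1-2/p},\qquad\|P_-f\|_{L^r}\les\big(t^{1/2}\jp B\big)^{-1/r},\quad r=2,q .
\]
The same holds with $\phi$ replaced by $-\phi$ throughout.
\end{lemma}
\begin{proof}
Let $d=\min(1,||\la|-\la_0|)$, with $d=1$ if $|x|\ge t$. From $2\phi'=t-x-(t+x)\la^{-2}$ we get $|\phi'|\gtrsim td|\om|^{-3}$ and $|\phi^{(j)}|\les t|\om|^{j+1}$ for $j\ge2$. The part of $f$ where $d\les t^{-1/2}$ is estimated by its size.

We cut the rest, by a smooth partition of unity $\chi_J$, into intervals $J$ of length a small multiple of $d\om^{-6}$. Choose $\nu\sim td|\om|^{-3}$ so that $\phi'\ge4\nu$ on $J$. Integration by parts shows that $\chi_J\om^{1-m}e^{i\phi}=h_J+\varrho_J$, where $h_J$ has spectrum in $[\nu,\infty)$ and
\[
\|\varrho_J\|_{L^r}\les|\om|^{1-m}|J|^{1/r}(\nu|J|)^{-1},\qquad r\ge1.
\]
Let $G_J$ be $G$ smoothly projected to frequencies below $\nu/2$. It is bounded, and $\|G-G_J\|_{L^r}\les\nu^{-1/r}$ for $r\ge p$. The product $G_Jh_J$ has integral zero and is annihilated by $P_-$. The difference $\chi_Jf-G_Jh_J$ is bounded by
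\[
|\om|^{C-m}\big(d^{1-1/p}(td)^{-1/p}+(td)^{-1}\big)\ \text{ in }L^1,\qquad|\om|^{C-m}(td)^{-1/r}\ \text{ in }L^r,\quad r=2,q .
\]
For given dyadic sizes of $\om$ and $d$ there are $O(|\om|^C)$ intervals. Since $p<2$, the sum over $d\gtrsim\jp Bt^{-1/2}$ gives the result.
\end{proof}

\begin{prop}\label{prop:decay}
We have $|\theta(t,x)|\les t^{-1/2}$. Moreover $|\Psi_\pm(t,x,\la)|\les1+|e(\la)|$ for real $\la$, where $\|e\|_{L^q}\les t^{-1/2q}$.
\end{prop}
\begin{proof}
Let $r=ge^{i\phi}$. By \eqref{eq:B1}, $D=1-|r|^2\ge K_0^{-4}$. The matrices
\[
M_+=\mu^+(I+\bar r\sigma_-),\qquad M_-=\mu^+(I+r\sigma_+)
\]
have columns $(\mu^-_1/\sa,\mu_2^+)$ and $(\mu_1^+,\mu_2^-/\bar\sa)$. So they are the boundary values of a function $M$ that is holomorphic off $\R$, with $M(\infty)=I$, $M(0)=e^{-\theta\sigma_1/2}$ and
\begin{equation}\label{eq:RH}
M_+=M_-\mathsf J,\qquad\mathsf J=\begin{pmatrix}1-|r|^2&-r\\ \bar r&1\end{pmatrix}.
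\end{equation}
Let $\mathcal C$ be the Cauchy integral, with boundary values $\mathcal C_\pm=\pm P_\pm$. Put $\Sigma=\{\phi'>0\}$ and $\mathsf d=\exp\mathcal C(1_\Sigma\ln D)$. Then $\mathsf d^{\pm1}$ are bounded, and $\mathsf d(0)=1$ since $1_\Sigma\ln D$ is even. Set
\[
\tilde r=r\,\mathsf d_+\mathsf d_-=r\,e^{i\mathcal H(1_\Sigma\ln D)},\qquad
W=\bar{\tilde r}\sigma_--\tilde r\sigma_+,\qquad W_+=1_{\Sigma^c}\bar{\tilde r}\sigma_--1_\Sigma\tilde r\sigma_+,\qquad W_-=W-W_+ .
\]
The jump of $\tilde M=M\mathsf d^{-\sigma_3}$ is $\tilde{\mathsf J}=(I-W_-)^{-1}(I+W_+)$. Define $e$ by $I+e=\tilde M_\pm(I\pm W_\pm)^{-1}$. Then
\begin{equation}\label{eq:BC}
\tilde M=I+\mathcal C\big((I+e)W\big),\qquad e=\mathcal C_WI+\mathcal C_We,\qquad\mathcal C_Wf=\mathcal C_-(fW_+)+\mathcal C_+(fW_-).
\end{equation}

We claim that
\begin{equation}\label{eq:res}
\|f\|_{L^j}\les\|f-\mathcal C_Wf\|_{L^j},\qquad f\in L^j,\quad j=2,q .
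\end{equation}
Let $F=f-\mathcal C_Wf$. The functions $\mathcal C_\pm(fW)=f(I\pm W_\pm)-F$ satisfy the jump relation $\tilde{\mathsf J}$ up to an error $O(|F|)$. So $\mathsf m_\pm=\mathcal C_\pm(fW)\mathsf d_\pm^{\sigma_3}$ lie in the Hardy spaces, and $\mathsf m_+(I-\bar r\sigma_-)=\mathsf m_-(I-r\sigma_+)+O(|F|)$. Projecting the two columns of this identity gives
\[
\mathsf m_{-,1}=-P_-\big(\bar r\,\mathsf m_{+,2}+O(|F|)\big),\qquad\mathsf m_{+,2}=-P_+\big(r\,\mathsf m_{-,1}+O(|F|)\big).
\]
By \eqref{eq:q} both are bounded in $L^j$ by $\|F\|_{L^j}$. The identity then bounds the other two columns, and \eqref{eq:res} follows.

By \eqref{eq:B2}, the functions $\om^m\tilde re^{-i\phi}1_\Sigma$ and $\om^m\tilde re^{-i\phi}1_{\Sigma^c}$ are bounded in $\cB$, and so is $(\la\om)^{-1}$. With $\tilde W=W/\la$, Lemma \ref{lem:osc} and \eqref{eq:res} therefore give
\[
\|e\|_{L^j}+\|\mathcal C_WI\|_{L^j}+\|\mathcal C_{\tilde W}I\|_{L^j}\les t^{-1/2j},\quad j=2,q,\qquad\Big|\int\tilde r\,\frac{d\la}\la\Big|\les t^{-1/2}.
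\]
This proves the bound for $\Psi_\pm$, since they differ from $I+e$ by bounded factors.

To estimate $\theta$ we evaluate \eqref{eq:BC} at $\la=0$. By duality
\[
\int e\tilde W=-\int(I+e)Z,\qquad Z=W_+\mathcal C_+\tilde W+W_-\mathcal C_-\tilde W .
\]
Now $\mathcal C_\pm\tilde W=\pm\tilde W_\pm+\mathcal C_{\tilde W}I$, and $W_\pm\tilde W_\pm=0$ pointwise. Hence $Z=W\mathcal C_{\tilde W}I$, which is a diagonal matrix. The $(1,2)$ entry of $\tilde M(0)$ thus gives
\begin{equation}\label{eq:recon}
2\pi i\sinh(\theta/2)=\int\tilde r\,\frac{d\la}\la+\int\big(e\,W\,\mathcal C_{\tilde W}I\big)_{12}\,d\la .
\end{equation}
Both terms are $O(t^{-1/2})$.
\end{proof}

\section{Higher derivatives and the curvature terms}
The estimates of this section are proved up to the slightly later time $T'=T+T^{3\kappa}$. The extra room is needed in Section 5.

\begin{lemma}\label{lem:high}
We have $\|u\|_{L^\infty}\les t^{-1/2}$ for $t\le T$. For $t\le T'$, both $u$ and $v$ satisfy
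\[
\|\pa^{\le N_0}u\|_{L^2}\les\ep t^{0+},\qquad\|\pa^{\le N_0}u\|_{L^\infty}\les t^{-1/2+},\qquad
\|\jp x^{N_0}\pa^{\le N_0}u\|_{L^2(|x|\ge2t)}\les\ep .
\]
\end{lemma}
\begin{proof}
The weight $\varpi=(1+(|x|-t)_+)^N$ satisfies $\varpi_t+|\varpi_x|\le0$. We use it in the energy identity, keeping the primitive of $\cN$ in the energy density and treating $Vu$ as a source. This gives $\|\varpi\pa^{\le1}u\|_{L^2}\les\ep t$. Together with Proposition \ref{prop:decay} and \eqref{eq:B2}, it proves the first claim.

Take $N=2j+1$ and apply $L^j$ to the equation for $v$. By \eqref{eq:local} and a $TT^*$ argument, sources in $L^1_tL^2_x+\jp x^{-5}L^2_{t,x}$ produce solutions that have bounded energy and lie in $\jp x^5L^2_{t,x}$. The Moser inequalities on unit intervals bound the localized terms by $\ep\|\jp x^{-5}\pa_x^{\le2j}u\|_{L^2_{t,x}}$, which can be absorbed. Thus $\mathcal E=\|(u,u_t)\|_{H^N\times H^{N-1}}$ satisfies
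\[
\mathcal E(t)\les\ep t^{1/2}+\int_1^t\|u\|_{L^\infty}^2\|u\|_{H^{N-1}}\,dt'.
\]
For any $\eta>0$ we have $\|u\|_{H^{N-1}}\le\eta\mathcal E+C_\eta\ep$, so Gronwall's lemma gives $\mathcal E\les\ep t^{1/2}$. Interpolation and the equation now prove the lemma for $t\le T$.

For $T\le t\le T'$, the value $u(t,x)$ depends only on the data at time $T$ in an interval of length $2T^{3\kappa}$. After cutting off these data, evenly in the odd case, their energy norm is $\les T^{-1/2+}$. Conservation of energy gives $\|u(t)\|_{L^\infty}\les T^{-1/2+}$. Hence $\int_T^{T'}\|u\|^2_{L^\infty}dt\les1$, and the argument above extends to $T'$.
\end{proof}

In particular \eqref{eq:B3} implies, for $I_S\subset[1,T']$,
\begin{equation}\label{eq:ell}
\|\ell\|_{L^2(I_S)}\les S^{-1/2+\delta/4},\qquad\ell\les t^{-1/2+}.
\end{equation}

\begin{lemma}\label{lem:jost}
Let $t\le T'$ and let $\la$ be real.

{\rm(a)} Fix $\kappa'>0$ and $j$. If $N_0$ is large and $|\om|\ge t^{\kappa'}$, then $|\Psi_\pm|\le2$ and $|\sB|\le o(1)|\om|^{-j}$.

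{\rm(b)} We have $|\Psi_\pm(t,0)|\les1$. In general $|\Psi_\pm(t,x)|\les1+e_1(\la)$, where $e_1$ is supported in $|\om|\le t^\kappa$, $\|e_1\|_{L^q}\les t^{-1/2q+}$ and $\|e_1\|_{L^\infty}\les t^{1/2q+}$.

{\rm(c)} If $|x|\le3t^\kappa$, then $\Psi_\pm(t,x)=\big(e^{-i\xi x\sigma_3/2}+O(t^{0+}\ell\jp\la^{-1})\big)\Psi_\pm(t,0)$.
\end{lemma}
\begin{proof}
By the reflection it suffices to prove (a) and (c) for $|\la|\ge1$. There $\mathsf X=-\frac i2\xi\sigma_3+O(|\pa^{\le1}\theta|)$, and the diagonal part of the error is $O(\theta^2/\la)$. One integration by parts in the Volterra equation gives (c).

For (a), note that $\pa^{\le N_0}\theta=o(1)$ uniformly. We diagonalize $\mathsf X$ by successive substitutions $\Psi=e^{Q_n}\tilde\Psi$, where $Q_n=o(1)\la^{-n}$ is off diagonal, lies in $\mathfrak{su}(1,1)$ and is supported in $|x|\le3t$. After $n$ steps the diagonal part is imaginary, and the $L^1_x$ norm of the off diagonal part is $o(1)t|\la|^{-n}$. Taking $n$ large gives (a).

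For (b), let first $t\le T$ and put $\mathsf K=\sup_\la|\Psi_\pm(t,x)|$. If $\mathsf K>2$, then (a) and \eqref{eq:bern} show that $|\Psi_\pm|\ge\mathsf K/2$ on a set of measure $\gtrsim t^{-1-2\kappa}$. Proposition \ref{prop:decay} then gives $\mathsf K\les t^{1/2q+}$, and (b) follows. On $[T,T']$ we use \eqref{eq:teq} for $|\om|\le2T^\kappa$. Here $\mathsf T-\frac i2\om\sigma_3=O(T^{-1/2+})$. As long as $\sup_x|\Psi_\pm|\les T^{1/2q+}$, the integral in \eqref{eq:teq} is $O(T^{-1/2+1/q+})$. Both bounds have small integral over $[T,T']$, so by continuity $|\Psi_\pm(t,x)|\les|\Psi_\pm(T,x)|$.
\end{proof}

We now split the curvature $\cF$. We have $(\square+1)v=F-\beta v^3+\alpha_5u^5$, where
\begin{equation}\label{eq:F}
F=-Vv+\alpha_2u^2+\alpha_3u^3+\alpha_4u^4-\beta(u^3-v^3)-\jp{\cN,Y}Y
\end{equation}
decays rapidly in $x$. Define
\[
\cF_1=\sqrt{6\beta}\,\chi(x/t^\kappa)F,\qquad\cF_2=\cF-\cF_1,\qquad E=(\square+1)\theta-\cF_1 .
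\]
All three are supported in $|x|\le3t$. By Lemma \ref{lem:high},
\begin{equation}\label{eq:E}
|\cF_1|\les t^{0+}\ell\jp x^{-5},\qquad
\big\|\jp x^5\big(E-\sqrt{6\beta}(\alpha_5u^5-\beta v^3)\big)\big\|_{L^2}\les t^{-3},\qquad|E|\les t^{-3/2+}.
\end{equation}
The cubic terms cancel in $\cF_2=E+\sinh\theta-\theta$, so $\|\cF_2\|_{L^2}\les t^{-2+}$ and $\|\cF_2\|_{L^1}\les t^{-3/2+}$.

\begin{lemma}\label{lem:curv}
For $t\le T'$ we have $\big\|\int_{\pm\infty}^0\cF_2\Psi_\pm^{-1}\sigma_1\Psi_\pm\,dx\big\|_{L^2(d\la)}\les t^{-3/2-4\delta+}$.
\end{lemma}
\begin{proof}
Divide $|x|\le3t$ into $O(t^{1/2+})$ intervals $J$ on which $\int_J|\pa^{\le1}\theta|\,dx\les1$, and choose points $x_J\in J$. On $J$,
\[
\Psi^{-1}\sigma_1\Psi=\Psi(x_J)^{-1}\sum_\pm e^{\pm i\xi(x-x_J)}\mathsf m_\pm(x,\la)\,\Psi(x_J),
\]
where $\mathsf m_\pm$ is bounded and $|\pa_x\mathsf m_\pm|\les|\pa^{\le1}\theta|$. This is uniform in $\la$, because the factor $e^{\theta\sigma_1/2}$ in the reflection commutes with $\sigma_1$.

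Let $f_J=\int_J\cF_2e^{\pm i\xi x}\mathsf m_\pm\,dx$. We integrate by parts onto $\mathsf m_\pm$ and apply Plancherel's theorem to the primitive of $\cF_2e^{\pm i\xi x}$. This gives $\|f_J\|_{L^2(d\la)}\les\|\cF_2\|_{L^2(J)}$. Also $\|f_J\|_{L^\infty}\les\|\cF_2\|_{L^1(J)}$. By Lemma \ref{lem:jost}(b), $\|e_1^2\|_{L^2}\les t^{1/q-1/2+}=t^{-4\delta+}$. So the norm in the lemma is at most
\[
C\sum_J\big(\|\cF_2\|_{L^2(J)}+t^{-4\delta+}\|\cF_2\|_{L^1(J)}\big)\les t^{-7/4+}+t^{-3/2-4\delta+}.\qedhere
\]
\end{proof}
We put $\ell_2=t^{-3/2-4\delta}+\ell^2$. By \eqref{eq:ell}, $\int_{I_S}\ell_2\,dt\les S^{-1/2-4\delta}$.

\section{The incoming radiation and the damping of the internal mode}
Let $n$ solve $(\square+1)n=E$ on each of the half lines $\pm x>0$, with $n(t,0)=0$ and $n=0$ for $t\le1$. This function measures the radiation that the long range term sends back to the origin.

\begin{prop}\label{prop:in}
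We have $\int_1^{T'}t^{2s}|n_x(t,0\pm)|^2dt\les1$.
\end{prop}
\begin{proof}
The estimates of Section 4 are invariant under the reflection, so we need only treat $x<0$. We use $\om$ as the variable. The map $\om\mapsto\la$ takes $\Im\om>0$ onto $\{|\la|>1,\ \Im\la>0\}$, and $\Im\xi>0$ there. For $f(\om)=\int_0^\infty\check f(\tau)e^{i\om\tau}d\tau$ let
\[
\|f\|_t^2=\int_0^\infty(t+\tau)^{2s}|\check f(\tau)|^2d\tau\sim t^{2s}\|f\|_{L^2(d\om)}^2+\|f\|_{\dot H^s(d\om)}^2,\qquad\text{so that}\quad\|f\|_{L^\infty}\les t^{-\delta}\|f\|_t .
\]
For $x\le0$ we have the classical formulas
\begin{equation}\label{eq:kernels}
\frac1\la=-i\int_0^\infty\frac{J_1(\tau)}\tau e^{i\om\tau}d\tau,\qquad
e^{-i\xi x}=e^{i\om|x|}-\int_{|x|}^\infty\frac{|x|J_1(\sqrt{\tau^2-x^2})}{\sqrt{\tau^2-x^2}}e^{i\om\tau}d\tau .
\end{equation}
The kernels are $O(\jp x^{5/2}\jp\tau^{-3/2})$. In particular, multiplication by $1/\la$ is bounded for $\|\cdot\|_t$.

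\emph{Step 1.} If $f$ is bounded and holomorphic in $\Im\la>0$, then
\begin{equation}\label{eq:convert}
\|f\|_t\les t^{1/2+2\delta}\big(\|f\|_{L^2(\R,d\la)}+t^{-1}\|\pa_\xi f\|_{L^2(\R,d\la)}\big).
\end{equation}
We may replace $f$ by $\la^2(\la+i)^{-2}f$, and hence $\pa_\xi$ by $\pa_\la$. The $L^2(d\om)$ norm is bounded by the Carleson embedding theorem. By conformal invariance of the Dirichlet integral,
\[
\|f\|^2_{\dot H^s(d\om)}=C\iint_{|\la|>1,\ \Im\la>0}|\pa_\la f|^2(\Im\om)^{-2\delta}\,dA(\la),\qquad2\Im\om=(1-|\la|^{-2})\Im\la .
\]
On a Whitney square at height $\eta$, the mean value of $1_{|\la|>1}(\Im\om)^{-2\delta}$ is $\les\eta^{-2\delta}+\eta^{-4\delta}$. Since $|\pa_\la f|^2$ is subharmonic, the integral is bounded by $\|f\|^2_{H^{1/2+2\delta}(d\la)}$. This gives \eqref{eq:convert}.

\emph{Step 2.} Write $\mu=\mu^-$. Let $w^x=\mu_{21}/\mu_{11}$ at the point $(t,x)$, and let $w$ be its value at $x=0$. From \eqref{eq:teq} we get the Riccati equation
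\begin{equation}\label{eq:riccati}
\dot w+i\om w=h+f,\qquad h=-\tfrac14\big(\theta_-+i\theta/\la\big)\big|_{x=0}+\tfrac14\int_{-\infty}^0\cF_1e^{-i\xi x}dx,
\end{equation}
where, with $\theta$ and $\mathsf T$ evaluated at $x=0$ in the first line,
\begin{align*}
f&=-\frac{i(\sinh\theta-\theta)}{4\la}-\frac{i(\cosh\theta-1)}{2\la}w-\mathsf T_{12}w^2-\frac14\int_{-\infty}^0\cF_1e^{-i\xi x}(w^x)^2dx+f_1,\\
f_1&=\frac1{4\mu_{11}(0)^2}\int_{-\infty}^0\Big(\cF_2(\mu_{11}^2-\mu_{21}^2)+\cF_1\big(\mu_{11}^2-\mu_{11}(0)^2\big)\big(1-(w^x)^2\big)\Big)e^{-i\xi x}dx .
\end{align*}
For $-3t^\kappa\le x\le0$ put $\epsilon^x=w-e^{-i\xi x}w^x$. The functions $f_1$ and $\epsilon^x$ are bounded and holomorphic in $\Im\la>0$. They are built from functions of type $t$, and their denominators have modulus between $1$ and $C$ on $\R$. So Lemmas \ref{lem:jost}(c) and \ref{lem:curv}, together with \eqref{eq:bern} and \eqref{eq:convert}, give
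\[
\|f_1\|_t\les t^{1/2+2\delta+}\ell_2,\qquad\|\epsilon^x\|_t\les t^{1/2+2\delta+}\ell,\qquad\|\epsilon^x\|_{L^\infty}\les t^{0+}\ell .
\]

Let $\mathsf N=\|w\|_t$. We claim that for real $\om$
\[
|w^x|\les t^{-\delta}\mathsf N+t^{-1/2+}.
\]
Where $\Im\xi\le t^{-\kappa}$, this follows from the bound for $\epsilon^x$. Elsewhere we integrate the equation $\pa_xw^x=i\xi w^x+O(t^{-1/2+})$ from $-\infty$. Also $\|w^x\|_{L^2(d\om)}\les1+\mathsf N$, since $\xi$ is real for $|\om|\ge1$.

To estimate $e^{-i\xi x}(w^x)^2$ in $\dot H^s$ we use finite differences and the identity
\[
c_1w_1^2-c_2w_2^2=(w_1+w_2)(c_1w_1-c_2w_2)-w_1w_2(c_1-c_2),\qquad c=e^{-i\xi x}.
\]
Since $|\pa_\om c|\le|x\om/\xi|$, we have $\|w^x\Delta_hc\|_{L^2}\les\jp x|h|^{3/4}(1+\mathsf N)$. It follows that
\[
\|e^{-i\xi x}(w^x)^2\|_t\les\|w^x\|_{L^\infty}\big(\|w-\epsilon^x\|_t+\jp x(1+\mathsf N)\big).
\]
The other terms of $f$ are simpler, and altogether
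\begin{equation}\label{eq:fbound}
\|f\|_t\les t^{1/2+2\delta+}\ell_2+t^{-\delta+}\ell\,(1+\mathsf N)^2 .
\end{equation}

\emph{Step 3.} Integrating \eqref{eq:riccati} gives
\[
e^{i\om t}w(t)=e^{i\om}w(1)+\int_1^te^{i\om t'}(h+f)\,dt'.
\]
The left side has spectrum in $[t,\infty)$, so we may restrict the spectrum of the right side to this interval. This removes the term with $\theta_-$. By \eqref{eq:E} and \eqref{eq:kernels}, the rest of $h$ has kernel $O(t^{0+}\ell\jp\tau^{-3/2})$. With $\mathsf I(t)=\int_1^t\|f\|_{t'}dt'$ we obtain
\[
\mathsf N\les\ep+\mathsf I+b,\qquad b(t)=t^{s+}\int_1^t\ell(t')\jp{t-t'}^{-1}dt',\qquad\|b\|_{L^2(I_S)}\les S^{5\delta/4+}.
\]
Insert this in \eqref{eq:fbound}. By \eqref{eq:ell} we get $\dot{\mathsf I}\le\ell_3(1+\mathsf I)^2$, where $\int_{I_S}\ell_3\,dt\les S^{-\delta/2}$. Choose $t_0$ so that $\int_{t_0}^{T'}\ell_3\,dt\le\frac14$. Since $\mathsf I(t_0)=o(1)$, it follows that $\mathsf I(T')\le1$.

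\emph{Step 4.} The function $\theta^0=\theta-n$ solves $(\square+1)\theta^0=\cF_1$ for $x<0$. Hence
\[
w^{\rm lin}=\tfrac14\int_{-\infty}^0e^{-i\xi x}\big(\theta^0_--i\theta^0/\la\big)dx\qquad\text{satisfies}\qquad\dot w^{\rm lin}+i\om w^{\rm lin}=h-\tfrac14n_x(t,0-).
\]
Subtracting this from \eqref{eq:riccati} gives
\[
\tfrac14\int_1^{T'}e^{i\om t}n_x(t,0-)\,dt=\Big[e^{i\om t}(w-w^{\rm lin})\Big]_1^{T'}-\int_1^{T'}e^{i\om t}f\,dt .
\]
The boundary term at $T'$ has spectrum in $[T',\infty)$. The other terms on the right are bounded in $H^s(d\om)$, by \eqref{eq:convert} at $t=1$ and by Step 3. Restricting the spectrum to $[1,T']$ proves the proposition.
\end{proof}

Let $R$ be as in Theorem \ref{thm:main}(iv), and put $\ell_1=\ep t^{-3}+\sup_{|x|\le3t^\kappa}|\pa^{\le2}R|$.

\begin{prop}\label{prop:R}
If $I_S\subset[1,T]$, then $\|\ell_1\|_{L^2(I_S)}\les\min\big(S^{-1/2-\delta+},\ep S^{1/2+}\big)$.
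\end{prop}
\begin{proof}
The second bound is contained in Lemma \ref{lem:high}. For the first we may take $S$ large. Put $X=7S^\kappa$. We begin by showing that
\begin{equation}\label{eq:nloc}
\|n(\cdot,x)\|_{L^2(I_S)}+\|n_x(\cdot,x)\|_{L^2(I_S)}\les S^{-s+},\qquad0<|x|\le X .
\end{equation}
Multiply $n$ by a cutoff in time that equals $1$ within distance $S^{3\kappa}/2$ of $I_S$ and vanishes beyond distance $S^{3\kappa}$. Taking the Fourier transform in $t$ gives $\hat n_{xx}+\xi^2\hat n=-\hat E_1$ with $\xi^2=\om^2-1$. Here $E_1$ is the cutoff of $E$ plus a commutator term.

We split smoothly into the regions $\xi^2\ge-2X^{-2}$ and $\xi^2\le-X^{-2}$. In the first we solve from $x=0$:
\[
\hat n(x)=\frac{\sin\xi x}\xi\,\hat n_x(0\pm)-\int_0^x\frac{\sin\xi(x-x')}\xi\hat E_1(x')\,dx'.
\]
In the second we use the Dirichlet Green's function, which decays on the scale $X$. In both cases the multipliers and their $x$ derivatives have $j$-th derivatives in $\om$ of size $O(X^{2j+2})$. Proposition \ref{prop:in} and $|E|\les t^{-3/2+}$ therefore give contributions $\les S^{-s+}$. The commutator term is polynomially bounded, since $\|\pa^{\le1}n\|_{L^2}\les t^{0+}$. It is supported at distance $S^{3\kappa}/2$ from $I_S$, so its contribution gains arbitrary powers of $X^2S^{-3\kappa}$. This proves \eqref{eq:nloc}.

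Let $\tilde n=(6\beta)^{-1/2}(1-\chi(x))n$. By \eqref{eq:ell}, \eqref{eq:E} and \eqref{eq:nloc},
\[
(\pa_t^2+L)(v-P_c\tilde n)=A^2P_c(\alpha_2Y^2)+P_cG,\qquad\|\jp x^5G\|_{L^2(I_S\times\R)}\les S^{-s+}.
\]
Convolution with $\jp t^{-3/2}$ preserves such a bound, as $\frac12<s<1$. So by \eqref{eq:local} the initial data and $G$ contribute $O(S^{-s+})$ to the norm in $L^2(I_S\times[-X,X])$.

It remains to treat $A^2=z^2+\bar z^2+2|z|^2$. For $j=0,2$ let
\[
Q_j(t)=\int_t^\infty e^{-ij\Omega\tau}\frac{\sin\tau\sqrt L}{\sqrt L}P_c(\alpha_2Y^2)\,d\tau,\qquad\text{so that}\quad Q_2(0)=P_cG_2,\quad2Q_0(0)=P_cG_0 .
\]
As in \cite{SW}, we have $\|\jp x^{-5}Q_j(t)\|_{L^2}\les\jp t^{-3/2}$. Indeed, near the frequency $2\Omega$ the spectral density is smooth and the integrand decays rapidly. Away from it we can do the $\tau$ integral and then apply \eqref{eq:local}. By \eqref{eq:system}, $(\pa_t-2i\Omega)z^2$ and $\pa_t|z|^2$ are $O(t^{-3/2})$. An integration by parts in Duhamel's formula thus shows that the contribution of $A^2$ is $2\Re(z^2P_cG_2)+|z|^2P_cG_0$, up to $O(t^{-3/2})$ in $\jp x^5L^2$.

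We conclude that $\|R\|_{L^2(I_S\times[-X,X])}\les S^{-s+}$. Interpolation with Lemma \ref{lem:high} gives the bound for $\ell_1$.
\end{proof}

Since $\ell_0\les|z|^2+\ell_1$, the integral in \eqref{eq:B3} is $o(1)$. This improves \eqref{eq:B3}. We also have $\int_1^T(\ell_1+t\ell_1^2)\,dt=o(1)$.

\begin{prop}\label{prop:z}
There are a polynomial change of variable $\zeta=z+O(|z|^2)$ and a time $t_1\in[1,T]$ such that $|\zeta|\le o(1)/t$ for $t<t_1$, while for $t>t_1$
\begin{equation}\label{eq:zeta}
\dot\zeta=\big(i\Omega+(i\Lambda-\Gamma/2)|\zeta|^2+\mathsf r\big)\zeta,\qquad\int_{t_1}^T|\mathsf r|\,dt=o(1).
\end{equation}
Moreover $|z|^2\le2/(\Gamma t)$ on $[1,T]$.
\end{prop}
\begin{proof}
We insert $v=2\Re(z^2P_cG_2)+|z|^2P_cG_0+R$ in \eqref{eq:system} and remove the nonresonant quadratic and cubic monomials in $z,\bar z$. This gives
\begin{equation}\label{eq:nf}
\dot\zeta=i\Omega\zeta+c_0|\zeta|^2\zeta+O\big(|\zeta|^4+|\zeta|\ell_1+\ell_1^2\big),\qquad
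2i\Omega c_0=\int\big(3(\alpha_3-\beta)Y^4+2\alpha_2Y^2(G_0+G_2)\big)dx .
\end{equation}
The components of $G_0$ and $G_2$ along $Y$ come from removing the quadratic monomials. By Green's formula $\Im\int\alpha_2Y^2G_2\,dx=-k(|\gamma_+|^2+|\gamma_-|^2)$, so $c_0=i\Lambda-\Gamma/2$.

Let $\eta^2=\int_1^Tt\ell_1^2dt=o(1)$. Let $t_1$ be the first time at which $|\zeta|\ge\eta/t$, or $T$ if there is none. As long as $|\zeta|\ge\eta/2t$ we have \eqref{eq:zeta}, with $|\mathsf r|\les|\zeta|^3+\ell_1+t\ell_1^2/\eta$. Then $\pa_t|\zeta|^{-2}=\Gamma-2|\zeta|^{-2}\Re\mathsf r$, so
\begin{equation}\label{eq:law}
|\zeta(t)|^{-2}=(1+o(1))\big(|\zeta(t_1)|^{-2}+\Gamma(t-t_1)\big).
\end{equation}
This shows that the lower bound persists. It also gives the upper bound, since $|\zeta(t_1)|\le o(1)/t_1$.
\end{proof}

\section{The ODE for the scattering data and the global bounds}
It remains to improve \eqref{eq:B1} and the bound for $g$ in \eqref{eq:B2}. By symmetry we take $\la>0$, and we use $\xi\in\R$ as the variable. Let $\Phi_\pm=e^{-i\om t\sigma_3/2}\Psi_\pm(t,0)$. By \eqref{eq:teq},
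\begin{gather}
\dot\Phi_\pm=(\cA+\cK)\Phi_\pm,\qquad\cA=h_\pm e^{-i\om t}\sigma_++\bar h_\pm e^{i\om t}\sigma_-,\label{eq:Phi}\\
h_\pm=\tfrac14\big(-\theta_-+i\theta/\la\big)\big|_{x=0}+\tfrac14\int_{\pm\infty}^0\cF_1e^{i\xi x}dx .\notag
\end{gather}
Let $J$ be an interval of length at most $1$ on which $\om\les t^\kappa$. Lemmas \ref{lem:jost}(c) and \ref{lem:curv} and \eqref{eq:bern} give
\begin{equation}\label{eq:K}
\|\cK\|_{L^2(J)}+t^{-1}\|\pa_\xi\cK\|_{L^2(J)}+t^{-1/2}\|\cK\|_{L^\infty(J)}\les t^{0+}\ell_2 .
\end{equation}
Inserting the expansion of $v$ we find
\[
h_\pm=c_\pm(\xi)\zeta^2+c_\pm'(\xi)\bar\zeta^2+c''_\pm(\xi)|\zeta|^2+h^R,\qquad
h^R=R_1(t)+\la^{-1}R_2(t)+\int R_3(t,x)e^{i\xi x}dx .
\]
The three coefficients are smooth, grow at most linearly together with their first derivatives, and depend only on the equation. The remainders satisfy $|R_1|+|R_2|+\jp x^3|R_3|\les\ell_1+t^{-3/2+}$.

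We compute $c_\pm$ at the resonance $\om=2\Omega$, that is, at $\xi^2=k^2$. Let $f_2=P_cG_2$. By \eqref{eq:F}, the coefficient of $z^2$ in $F$ is $-Vf_2+P_c(\alpha_2Y^2)=-f_2''-\xi^2f_2$. Since $\om-1/\la=\xi$, the coefficient of $z^2$ in $-\theta_-+i\theta/\la$ is $\sqrt{6\beta}\,(f_2'-i\xi f_2)$. The boundary terms at $x=0$ therefore cancel, and
\begin{equation}\label{eq:c}
c_\pm=\frac{\sqrt{6\beta}}4\lim_{x\to\pm\infty}(f_2'-i\xi f_2)e^{i\xi x},\qquad
|c_\pm(\pm k)|^2=\tfrac32\beta k^2|\gamma_\pm|^2,\qquad c_\pm(\mp k)=0 .
\end{equation}

Let $d=|\om-2\Omega|$. We write $C_0$ for constants that depend only on the equation. From \eqref{eq:nf} and Proposition \ref{prop:z},
\[
\int_t^T\big(|(\pa_t-2i\Omega)\zeta^2|+|\pa_t|\zeta|^2|\big)dt'\le C_0/t .
\]
Hence for $t\le t'\le T$
\begin{equation}\label{eq:osc}
\Big|\int_t^{t'}\zeta^2e^{-i\om\tau}d\tau\Big|\le\frac{C_0}{dt},\qquad
\Big|\int_t^{t'}\bar\zeta^2e^{-i\om\tau}d\tau\Big|+\Big|\int_t^{t'}|\zeta|^2e^{-i\om\tau}d\tau\Big|\le\frac{C_0}t .
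\end{equation}

\begin{lemma}\label{lem:bounded}
We have $|\Phi_\pm|\le C_0$. If $t'\ge t\ge\max(\om^{1/\kappa},1/d)$, then
\begin{equation}\label{eq:incr}
|\Phi_\pm(t')-\Phi_\pm(t)|\les t^{-\delta/2}+(dt)^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
Let $t_0$ be a large fixed time and $t_*=\max(t_0,\om^{1/\kappa})$. By Lemma \ref{lem:jost}(a), $|\Phi_\pm|\le2$ for $t\le t_*$. For $t\ge t_*$, the integral of $|h^R|+|\cK|$ from $t$ to $T$ is $\les t^{-\delta+}$.

Let $\cA_0$ be the part of $\cA$ that contains $\bar\zeta^2$ and $|\zeta|^2$ in $h_\pm$, and also $\zeta^2$ if $d\ge\Omega-\frac12$. By \eqref{eq:osc}, $\mathcal P=\int_t^T\cA_0\,d\tau=O(t^{-1+})$. The substitution $\Phi_\pm=(I-\mathcal P)\Phi$ removes $\cA_0$, at the cost of another term whose integral from $t$ to $T$ is $\les t^{-\delta+}$. If $t_0$ is large, all these terms have integral less than $1$. This proves the lemma for $d\ge\Omega-\frac12$.

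For smaller $d$ the term $c_\pm\zeta^2e^{-i\om t}$ remains. For $t\ge C_0/d$ we remove it in the same way. Its primitive is at most $C_0/dt$, so the error is at most $C_0/(dt^2)$ plus a term with small integral. Thus $\Phi$ changes by a factor at most $C_0$ after time $C_0/d$, and \eqref{eq:incr} holds.

Now let $t\le C_0/d$. We may replace $c_\pm(\xi)$ by its value $c$ at the nearest resonant point, with an error $O(d)$. Before the time $t_1$ of Proposition \ref{prop:z} we have $\int|\zeta|^2dt=o(1)$. After $t_1$ we put $\Phi=e^{i(2\arg\zeta-\om t)\sigma_3/2}\tilde\Phi$. By \eqref{eq:zeta},
\[
\pa_t\tilde\Phi=|\zeta|^2\begin{pmatrix}-i\Lambda&c\\ \bar c&i\Lambda\end{pmatrix}\tilde\Phi+\mathcal R\tilde\Phi,\qquad\int^{C_0/d}|\mathcal R|\,dt\le C_0 .
\]
This is a perturbation of \eqref{eq:ODE}. By \eqref{eq:cond} and \eqref{eq:c} the matrix has distinct imaginary eigenvalues, so it generates a bounded group. Gronwall's lemma completes the proof.
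\end{proof}

We now fix $K_0=2C_0$. Then Lemma \ref{lem:bounded} improves \eqref{eq:B1}.

\begin{lemma}\label{lem:besov}
Let $s'=\frac12+\frac\delta2$, let $J$ be an interval of length at most $1$, and let $0<h\le1$. If $d\ge d_1>0$ on $J$, then
\begin{equation}\label{eq:far}
\|\Delta_h\Phi_\pm(t)\|_{L^2(J)}\les_{d_1}\om^{1/\kappa}h^{s'}.
\end{equation}
If $d\le\Omega-\frac12$ on $J$, then $\|\Delta_h\Phi_\pm(t)\|_{L^p(J)}\le C_1h^{1/p}$, where $C_1$ depends only on the equation and on $p$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:bounded} we may assume that $h$ is small. For $t\le t_*$ we use \eqref{eq:bern}. In the second case $t_*=t_0$, and then $\Delta_h\Phi_\pm=o(1)h$. For later times we use
\[
\pa_t\big(\Phi_\pm(\xi+h)^{-1}\Phi_\pm(\xi)\big)=-\Phi_\pm(\xi+h)^{-1}\,\Delta_h(\cA+\cK)\,\Phi_\pm(\xi).
\]
By \eqref{eq:K}, the contribution of $\cK$ from a dyadic interval $I_S$ is $\les h^{s'}S^{-\delta}$ in $L^2(J)$.

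For $\cA$ we integrate by parts in $t$ on $I_S$. The quantity $\int_{I_S}\sup_J|\dot\Phi_\pm|\,dt$ is $\les S^{0+}$ in general, and at most $C_0$ in the second case. So it suffices to estimate $\Delta_h\int_S^t\cA\,d\tau$ for each $t\in I_S$.

The nonresonant terms give $O(\min(1,hS)S^{-1+})$, by \eqref{eq:osc} and its analogue with an extra factor $\tau$. In the same way the resonant term is at most $C_0\min(1,hS)\jp{Sd}^{-1}$, with $d$ taken at some point of $[\xi,\xi+h]$ when $hS\le1$, and summed over the two endpoints otherwise. Its $L^p(J)$ norm is at most $C_1\min(1,hS)S^{-1/p}$. The sum over dyadic $S$ is at most $C_1h^{1/p}$.

The term $h^R$ is a superposition of smooth multiples of functions $f(\om)=\int_S^tR_j(\tau)e^{-i\om\tau}d\tau$. By Plancherel's theorem
\[
\|f\|_{L^2(d\om)}+S^{-1}\|f'\|_{L^2(d\om)}+S^{-1/2}\|f\|_{L^\infty}+S^{-3/2}\|f'\|_{L^\infty}\les S^{-s+}.
\]
We have $d\om=\xi\,d\xi/\om$. On the set $|\xi|\sim\eta$, with $h\les\eta\le1$, or on $J$ with $\eta=1$ when $|\xi|\ge1$, we thus get
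\[
\|\Delta_h(f\circ\om)\|_{L^2(d\xi)}\les S^{-s+}\eta^{-1/2}\min(1,hS\eta)\le S^{-s+}\eta^{s'-1/2}(hS)^{s'}.
\]
On $|\xi|\les h$ we get $S^{-s+}(hS)^{1/2}\min(1,Sh^2)\le S^{-s+}(hS)^{s'}$. Summing over dyadic $\eta$, we see that $h^R$ contributes $\les h^{s'}S^{-\delta/2+}$.

The sum over $S\ge t_*$ proves \eqref{eq:far}. In the second case, all terms except the resonant one add up to less than $h^{1/p}$ if $t_0$ is large, because $s'>1/p$.
\end{proof}

We can now close the bootstrap. The function $g$ is a Lipschitz function of $\Phi_+$ and $\Phi_-$. Let $d\ge\frac12(\Omega-\frac12)$. We apply Lemma \ref{lem:jost}(a) up to the time $\max(t_0,\om^{1/\kappa'})$ and \eqref{eq:incr} afterwards, with $t_0$ large and $\kappa'$ small. This gives $|g|\le o(1)\om^{-j}$ for any prescribed $j$. Since $1/p<s'$, interpolation with \eqref{eq:far} gives
\[
\|\Delta_hg\|_{L^p(J)}\le o(1)\om^{-j}h^{1/p},
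\]
again for any prescribed $j$. Changing variables from $\xi$ to $\la$ costs only a fixed power of $\om$, so this region contributes $o(1)$ to $\|\om^mg\|_\cB$. By Lemma \ref{lem:besov}, the two intervals around $\xi=\pm k$ contribute a constant that depends only on the equation and on $p$.

We take $K_1$ larger than twice this constant and larger than $2\Gamma^{-1/2}$. With Proposition \ref{prop:z}, this improves \eqref{eq:B2}. Hence $T=\infty$, and parts (i) and (iv) of Theorem \ref{thm:main} follow from Lemma \ref{lem:high} and Proposition \ref{prop:R}.

\section{The asymptotics}
\emph{Proof of {\rm(iii)}.} If $t_1=\infty$ in Proposition \ref{prop:z}, then $z=O(1/t)$. Otherwise \eqref{eq:law} gives $|\zeta|\sim t^{-1/2}$ for large $t$, so that $\int_t^\infty|\mathsf r|\,dt'=O(t^{-\delta+})$. Integrating the modulus and then the argument in \eqref{eq:zeta} gives the stated formula.

By Proposition \ref{prop:R}, $\int_1^\infty\ell_1^2dt\les\ep^{1+\delta/2}$. If $|z(1)|\ge\ep^{1+\delta/4}$, then $\int_1^\infty\ell_1^2/|\zeta|\,dt=o(1)$ as long as $|\zeta|\gtrsim\min(|z(1)|,t^{-1/2})$. The proof of \eqref{eq:law} then applies from the time $1$, and this gives the last claim in (iii).

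\medskip
\emph{Proof of {\rm(ii)}.} Now $\ep$ is fixed, and limits are taken as $t\to\infty$. Consider a compact set of $\la>0$ on which $\om\ne2\Omega$. By \eqref{eq:incr}, $g(t)$ converges there to a limit $g_\infty$ at the rate $t^{-\delta/2}$. By \eqref{eq:far} it is uniformly H\"older continuous there. Put
\[
\nu(y)=-\frac1{2\pi}\ln\big(1-|g_\infty(e^y)|^2\big).
\]
Take any sequence of points with $\rho_n\to\infty$ and $y_n\to y$, where $|\sinh y|\ne k$. We evaluate \eqref{eq:recon} along it.

Near $\la_0=e^{y_n}$ write $\la=\la_0(1+\sqrt{2/\rho_n}\,\eta)$. Then $\phi=\rho_n+\eta^2+o(1)$. By H\"older continuity near $\la_0$, and dominated convergence elsewhere,
\[
\mathcal H(1_\Sigma\ln D)=\nu(y_n)\ln\rho_n-2\nu(y)\ln|\eta|+\Theta(y)+o(1)
\]
for a real constant $\Theta(y)$. So with $\psi_n=\rho_n+\nu(y_n)\ln\rho_n$ we have, boundedly and for every $\eta\ne0$,
\[
e^{-i\psi_n}\tilde r\longrightarrow r^0(\eta)=g_\infty(e^y)e^{i\Theta(y)}|\eta|^{-2i\nu(y)}e^{i\eta^2}.
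\]
The constant phase $\psi_n$ only conjugates $W$ and $e$ by a diagonal matrix, and we remove it near $\la_0$. Let $W^0$ be defined from $r^0$ as in Section 3, with $\Sigma=\{\eta>0\}$.

Apply Lemma \ref{lem:osc} with $B$ large. It shows that the parts of $W$ at distance more than $Bt^{-1/2}$ from $\pm\la_0$ contribute little to $t^{1/2}\int\tilde r\,d\la/\la$, and little to $t^{1/4}\mathcal C_WI$ and $t^{1/4}\mathcal C_{\tilde W}I$ in $L^2$. The remaining parts converge in $L^2$ after rescaling. Hence, up to an error $o(t^{-1/4})$ in $L^2(d\la)$, the function $\mathcal C_WI$ is the sum of a profile $F^0\in L^2(d\eta)$ at $\la_0$ and its mirror image at $-\la_0$. Here $F^0$ is the limit of $\mathcal C_{\chi(\eta/B)W^0}I$ as $B\to\infty$. The same holds for $\mathcal C_{\tilde W}I$, with factors $\pm1/\la_0$.

The functions $e$ are bounded in $L^2(d\eta)$. Testing \eqref{eq:BC} against a fixed function of $\eta$, we see that any weak limit $e^0$ solves
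\[
e^0=F^0+\mathcal C_{W^0}e^0 .
\]
The proof of \eqref{eq:res} applies to $W^0$, with $\mathsf d=(-\eta)^{-i\nu}$, so $e^0$ is unique. We can therefore pass to the limit in \eqref{eq:recon}. By symmetry, the contribution from $-\la_0$ is minus the conjugate of the one from $\la_0$. We obtain
\begin{equation}\label{eq:limit}
\theta=\frac2\pi\sqrt{\frac2{\rho_n}}\Big(\Im\big(e^{i\psi_n}\mathcal M(y)\big)+o(1)\Big),\qquad
\mathcal M=\lim_{B\to\infty}\int\chi(\eta/B)r^0\,d\eta+\int(e^0W^0F^0)_{12}\,d\eta .
\end{equation}

To find $|\mathcal M|$ we use the long time asymptotics of the defocusing cubic Schr\"odinger equation \cite{DZ2}, in the following form. Let $G\in C_0^\infty$ with $\sup|G|<1$. Let $M$ solve \eqref{eq:RH} with $r=G(\la)e^{i\tau\la^2}$ and $M(\infty)=I$. Then
\[
\lim_{\tau\to\infty}\tau\,\Big|\lim_{\la\to\infty}\la M_{12}\Big|^2=-\frac1{4\pi}\ln\big(1-|G(0)|^2\big).
\]
Take $G(0)=g_\infty(e^y)$. The argument above, now with one stationary point and without the factor $1/\la$, identifies the left side with $|\mathcal M|^2/4\pi^2$. Hence $|\mathcal M|^2=2\pi^2\nu$.

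Since $\theta=\sqrt{6\beta}\,v$ inside the light cone, \eqref{eq:limit} says that $v$ has the form \eqref{eq:asym}, with $a^2=8\nu/3\beta$ and $b=\arg\mathcal M-\pi/2$. Indeed the coefficient of $\ln\rho$ is $\nu=\frac38\beta a^2$. The function $a$ is bounded by \eqref{eq:B1}. As \eqref{eq:limit} holds along every sequence with $y_n\to y$, the function $\mathcal M$ is continuous and the convergence is locally uniform. This completes the proof of Theorem \ref{thm:main}.

\end{document}
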